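\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[colorlinks, linkcolor=blue]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbb X}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\rad}{\mathfrak r}
\newcommand{\sB}{\mathsf B}
\newcommand{\sEnd}{\mathcal End\,}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
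\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Conjugacy classes in unitriangular groups]
{The number of conjugacy classes in Sylow $p$-subgroups \\ of $\GL_n(q)$ is not polynomial on residue classes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\U_n(q)$ be the group of upper unitriangular $n\times n$ matrices over $\F_q$. Higman's conjecture states that its number $k(\U_n(q))$ of conjugacy classes is a polynomial in $q$. The natural weakening is that it is polynomial on residue classes (PORC). We prove that this weakening is false for all sufficiently large $n$. More precisely, for such $n$ there is no modulus $N$ for which $k(\U_n(p))$ agrees with a polynomial at all large primes $p\equiv1 \bmod N$. The same holds if $p$ is also required to split completely in a number field fixed in advance.

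The proof uses a congruence modulo an auxiliary prime $\ell$ to isolate, within $k(\U_{71\ell}(p))$, the number of points of an explicit variety of dimension $23$ which carries a holomorphic form of top degree.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $q$ be a power of a prime $p$ and let $\U_n(q)$ be the group of upper unitriangular $n\times n$ matrices over $\F_q$, a Sylow $p$-subgroup of $\GL_n(q)$. The conjecture that the number $k(\U_n(q))$ of its conjugacy classes is a polynomial in $q$ goes back to Higman \cite{HI}. It was refined in terms of character degrees by Lehrer \cite{LH} and Isaacs \cite{IS}, and extended to finite Chevalley groups by Goodwin and R\"ohrle \cite{GR}.

Polynomiality was established by computer for $n\leq13$ by Vera-L\'opez and Arregi \cite{VLAR} and for $n\leq 16$ by Pak and Soffer \cite{PS}. For Chevalley groups in good characteristic, Goodwin, Mosch and R\"ohrle \cite{GMR,GMR2} settled all types of rank at most $8$ other than $E_8$. For $E_8$ they raised in \cite{GMR} the possibility that the class number is only \emph{polynomial on residue classes} (PORC), that is, given by one polynomial for each residue of $q$ modulo some fixed integer. This is the usual substitute for polynomiality in the enumerative theory of $p$-groups and of groups of Lie type.

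There is also evidence in the other direction. Halasi and P\'alfy \cite{HP} showed that class numbers of pattern subgroups of $\U_n(q)$ need not be polynomial. Pak and Soffer \cite{PS} found a non-polynomial summand in an expression for $k(\U_{59}(q))$, and conjectured that polynomiality fails for $n\geq59$. Such results do not decide the behaviour of the whole sum, because irregular summands may cancel. The same difficulty arises with the non-PORC families of $p$-groups found by du Sautoy and Vaughan-Lee \cite{DVL}.

In this paper we rule out such cancellation, and show that congruence conditions cannot repair Higman's conjecture. We write $\mu_N$ for the group of $N$-th roots of unity.

\begin{thm}
\label{thm:main}
Let $K$ be a number field. For all but finitely many $n$, there do not exist a positive integer $N$ and a polynomial $F\in\Q[x]$ such that $k(\U_n(p))=F(p)$ for all sufficiently large primes $p$ that split completely in $K(\mu_N)$.

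In particular, $k(\U_n(q))$ is not polynomial on residue classes when $n$ is sufficiently large, even if $q$ is restricted to primes and finitely many primes are excluded.
\end{thm}

Consequently the PORC versions of the conjectures of Lehrer and Isaacs fail for all large $n$, as does the PORC version of the generalized Higman conjecture in type $A$.

The starting point is the method of \cite[\S5]{GMR}, where a torus action is used to compute a class number modulo powers of $q-1$. We interpret coadjoint orbits as modules over the singularity $X^2+Y^3+Z^n=0$. The graded modules are counted by a polynomial, and the others fall into orbits of size $q-1$. For $n=71\ell$ with $\ell$ prime, a symmetry of order $\ell$ expresses the number of these orbits modulo $\ell$ as a linear combination of point counts of varieties \emph{that do not depend on $\ell$}. The coefficients count lattice points in polytopes. Only $70$ of the relevant coefficients are sensitive to $\ell$ modulo $71$, so varying $\ell$ separates the corresponding varieties from all the rest. One of these can be written down explicitly, and Hodge theory shows that its point count is not PORC.

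We rely on Mellit's count of parabolic Higgs bundles \cite{ME}, which builds on work of Mozgovoy and Schiffmann \cite{MS}. Our passage from modules to Higgs bundles adapts Langton's argument \cite{LA} in the form used by Chen and Sun \cite{CS}. A different link between nilpotent operators and the weight type $(2,3,n)$ was found by Kussin, Lenzing and Meltzer \cite{KLM}.

The paper is arranged as follows. Section \ref{sec:theor} introduces the modules and collects the results that we quote. The congruence modulo $\ell$ is proved in Section \ref{sec:congr}. In Section \ref{sec:first} we reduce to graded modules, and in Section \ref{sec:depend} we determine how the resulting sum depends on $\ell$. The varieties that remain are studied in Section \ref{sec:variet}, and Theorem \ref{thm:main} is deduced in Section \ref{sec:resul}.

\section{Theoretical background}
\label{sec:theor}

We write $\F=\F_q$ and always assume that $p$ is large compared with $n$. Congruences modulo $q-1$ are taken in $\Z[1/q]$, so factors that are powers of $q$ may be ignored in them. We make repeated use of the following consequence of Lang's theorem.
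\begin{itemize}
\item[(T)] A Frobenius-stable orbit of dimension $d$ of a split torus has exactly $(q-1)^d$ rational points.
\end{itemize}

Let $A=\F[[X,Y]]$ and $f=X^2+Y^3$, so that $A/fA=\F+t^2\F[[t]]$. A \emph{chain} of rank $r$ is a descending sequence $\Lambda=(\Lambda_s)_{s\in\Z}$ of free $A$-modules of rank $r$ such that $\Lambda_{s+r}=f\Lambda_s$ and each $\Lambda_s/\Lambda_{s+1}$ has rank one over $A/fA$. A direct sum decomposition of $\Lambda$ distributes these $r$ steps among the summands. \emph{Graded chains} are defined in the same way over $\F[X,Y]$, with $\deg X=3$ and $\deg Y=2$. An object is \emph{gradable} if it is the completion of a graded one. The grading gives an action of $\Gm$ on $A$, and so an action $\Lambda\mapsto\lambda^*\Lambda$ on isomorphism classes, which fixes the gradable classes.

We use the following standard facts, both for chains and for the modules introduced below. The Krull--Schmidt theorem holds. An indecomposable graded object has indecomposable completion, and the completion determines it up to a shift of grading, see \cite{AR}. Hence summands of gradable objects are gradable. Finally, by an object over $\bar\F$ we mean one over a finite extension of $\F$, and a Frobenius-stable class of absolutely indecomposable objects comes from a unique class over $\F$.

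Let $a_r$ be the number of isomorphism classes of indecomposable chains of rank $r$, and let $B\subseteq\GL_r$ be the group of upper triangular matrices, with Lie algebra $\mathfrak b$.

\begin{lem}
\label{lem:chains}
\begin{enumerate}
\item Isomorphism classes of chains of rank $r$ correspond bijectively to $B(q)$-orbits on $\mathfrak{gl}_r/\mathfrak b$. Indecomposable chains are absolutely indecomposable.
\item With $\pi$ running over the set partitions of $\{1,\dots,r\}$, we have
\begin{equation}
\label{e:classes}
k(\U_r(q))=\sum_\pi\prod_{I\in\pi}(q-1)^{|I|-1}a_{|I|}.
\end{equation}
\item If $\Lambda$ is not gradable and $\lambda^*\Lambda\cong\Lambda$, then $\lambda^{r!}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1): A module between $f\Lambda_0$ and $\Lambda_0$ is free if and only if the quotient of $\Lambda_0$ by it is torsion-free over $A/fA$. So a chain with $\Lambda_0=A^r$ is the same as a complete flag of direct summands of $\F[[t]]^r$. The image of $\GL_r(A)$ in $\GL_r(\F[[t]])$ consists of the matrices that are constant modulo $t^2$. Therefore isomorphism classes are $\GL_r(q)$-orbits of flags over $\F[t]/(t^2)$. Fixing the flag modulo $t$, we obtain the $B(q)$-orbits on the tangent space $\mathfrak{gl}_r/\mathfrak b$.

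An endomorphism acts on each step of the flag by an element of $\F[[t]]$. Taking constant terms gives a homomorphism $\End\Lambda\to\F^r$ whose kernel is topologically nilpotent. So $\End\Lambda$ modulo its radical is $\F^c$, where $c$ is the number of indecomposable summands of $\Lambda$.

(2): If $\Lambda$ corresponds to $\xi$, then $\Aut\Lambda$ maps onto the stabilizer of $\xi$ in $B(q)$ with pro-$p$ kernel. Hence the $B(q)$-orbit of $\xi$ splits into $(q-1)^{r-c}$ orbits of $\U_r(q)$. Now $\mathfrak{gl}_r/\mathfrak b$ is dual to the Lie algebra of $\U_r$, so the total number of $\U_r(q)$-orbits on it is $k(\U_r(q))$.

(3): The group $\Gm$ acts by scaling $\xi$. Passing to semisimple parts and conjugating, we may assume that a diagonal matrix sends $\xi$ to $\lambda\xi$. View the nonzero entries of $\xi$ as the arrows of a graph on $r$ vertices. If every cycle has equally many arrows in both directions, then there is $\nu\in\Z^r$ with $\nu_j=\nu_i+1$ whenever $\xi_{ij}\neq0$, and $\nu$ defines a grading of $\Lambda$. Otherwise a simple cycle gives $\lambda^m=1$ for some $1\leq m\leq r$.
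\end{proof}

Let $\cG_r$ be the set of classes of indecomposable graded chains of rank $r$ up to shift, and let $g_r=|\cG_r|$. Let $o_r$ be the number of Frobenius-stable $\Gm$-orbits of non-gradable indecomposable chains of rank $r$ over $\bar\F$. Then (T) and Lemma \ref{lem:chains}(3) give
\begin{equation}
\label{e:ago}
a_r=g_r+(q-1)o_r.
\end{equation}
The proof of Lemma \ref{lem:chains}(1), carried out with gradings, identifies graded chains with pairs $(\nu,\xi)$ as in the proof of (3), up to the centralizer of $\nu$ in $B(q)$. For an indecomposable chain the graph of $\xi$ is connected, so there are finitely many $\nu$ with $\min\nu_i=0$. We normalize the entries of $\xi$ along a spanning tree, chosen once for each graph, to be $1$. This yields a constructible family over $\Z$ in which each member of $\cG_r$ occurs a power of $q$ times.

Now let $n$ be prime to $6$ and let
$$ S=\F[X,Y,Z]/(f+Z^n),\qquad \deg X=3n,\quad \deg Y=2n,\quad\deg Z=6, $$
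with completion $\hat S$. For a divisor $d$ of $n$, let $\cC_d$ be the category of $\Z/d$-graded reflexive $\hat S$-modules $M$ such that every graded piece of $M/ZM$ has rank at most one over $A/fA$. The \emph{type} of $M$ is the set of degrees in which this rank is one, and the type is \emph{full} if it is all of $\Z/d$. As for chains, $\End M$ modulo its radical is $\F^{c(M)}$, where $c(M)$ is the number of indecomposable summands. These summands have disjoint types.

Given a chain $\Lambda$ of rank $r$ and a strictly increasing sequence of integers $\alpha=(\alpha_s)_{s \in \Z}$ with $\alpha_{s+r}=\alpha_s+n$, we put
\begin{equation}
\label{e:module}
M(\Lambda,\alpha)=\sum_{s\in\Z}\Lambda_sZ^{-\alpha_s}\F[Z].
\end{equation}
This is an object of $\cC_n$ of type $\{-6\alpha_s\}$. An $\hat S$-module is reflexive if and only if it is finitely generated and free over $A$. So \eqref{e:module} identifies the objects of $\cC_n$ of any given type of size $r$ with the chains of rank $r$. The same formula applies to graded chains and gives graded $S$-modules.

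Graded reflexive $S$-modules are the vector bundles on the weighted projective line $\X=\X_n=[(\Spec S\setminus0)/\Gm]$, see \cite{GL}. This is $\mathbb P^1$ with orbifold points of orders $2$, $3$ and $n$. The last of these is $\infty=\{Z=0\}$, and the canonical bundle is $\cO(n-6)$. We normalize degrees so that $\cO(1)$ has degree one. A \emph{Higgs bundle} is a vector bundle $E$ with a map $E\to E(n-6)$, or equivalently a map $E\to E(n)$ that vanishes at $\infty$. Bundles on $\X$ are parabolic bundles on $\mathbb P^1$, and these Higgs bundles are the strictly parabolic ones. The \emph{class} of a bundle consists of its rank, its degree and its weights at the three orbifold points. We need the following part of \cite[\S7]{ME}.

\begin{thm}[Mellit]
\label{thm:mellit}
For a fixed class, the number of absolutely indecomposable vector bundles on $\X$, and the number of semistable Higgs bundles on $\X$ weighted by $1/|\Aut|$, are given by rational functions of $q$.
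\end{thm}

In particular $g_r$ is a rational function of $q$ taking integer values, and hence a polynomial.

By a \emph{counting function} we mean a $\Q$-linear combination $V$ of functions $p\mapsto|\mathcal X(\F_p)|$, where the $\mathcal X$ are schemes of finite type over $\Z$. Let $E(V;x,y)$ be the corresponding combination of Hodge--Deligne polynomials of the varieties $\mathcal X(\C)$. We let $\cH(V)\in\Q[x^{\pm1}]/\Q$ be the class of $E(V;x,x^{-1})$ modulo constants.

\begin{lem}
\label{lem:galois}
Let $K$ be a number field and let $V$ be a counting function with $\cH(V)\neq0$. Then for all sufficiently large primes $\ell$ and all $N$, the residue of $V(p)$ modulo $\ell$ is not eventually constant on the primes $p$ that split completely in $K(\mu_N)$.
\end{lem}

\begin{proof}
We may assume that $K$ is Galois. By resolution of singularities we may also assume that $V$ is an integral combination of smooth projective varieties $\mathcal X$ over $\Q$. Let $\Sigma$ be a finite set of primes containing those that ramify in $K$ and those of bad reduction, and fix $p_0\notin\Sigma$. For large $\ell$, the representations $H^i(\mathcal X_{\bar\Q},\bar\F_\ell)$ of $G_\Q=\Gal(\bar\Q/\Q)$ have the following properties.
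\begin{enumerate}
\item For a fundamental character $\psi$ of suitable level $m$, inertia at $\ell$ acts on the semisimplification through characters $\psi^{-(h_0+h_1\ell+\dots+h_{m-1}\ell^{m-1})}$ with digits $0\leq h_s\leq i$. Exactly $h^{h,i-h}(\mathcal X)$ of them have $h_0=h$. See \cite{FL,FM}.
\item At each prime in $\Sigma$, an open subgroup of inertia that is independent of $\ell$ acts unipotently, see \cite[Prop.\ 6.3.2]{BE}. We may take it to fix $K$.
\item The eigenvalues of geometric Frobenius at $p_0$ are reductions of algebraic integers of absolute value $p_0^{i/2}$ that are independent of $\ell$ (Deligne).
\end{enumerate}
For a composition factor $W$ of such an $H^i$, let $P_W$ be the average of $x^{2h_0-i}$ over its inertia characters. Then $E(V;x,x^{-1})$ is the sum of the $\dim W\cdot P_W$, taken with the signed multiplicities of the $W$.

Let $G'=\Gal(\bar\Q/K(\mu_N))$. Suppose that composition factors $W$ of $H^i$ and $W'$ of $H^{i'}$ have a common constituent on $G'$. We claim that $P_W=P_{W'}$. By Clifford theory there is a character $\chi$ of $G_\Q$ such that the restrictions of $W\otimes\chi$ and $W'$ to $G_K$ are multiples of the same module. Write $\chi=\varepsilon^{-a}\chi_0$, where $\varepsilon$ is the cyclotomic character, $|a|<\ell/2$, and $\chi_0$ is unramified at $\ell$. On inertia we have $\varepsilon=\psi^{1+\ell+\dots+\ell^{m-1}}$. As $\ell$ is large, it follows that the digits for $W'$ are those for $W$ increased by $a$. In particular, $a$ is bounded independently of $\ell$. By (2), so is the order of $\chi_0$. By (3), we therefore have a congruence $\gamma'^e\equiv(p_0^a\gamma)^e$ modulo a prime above $\ell$, where $\gamma$ and $\gamma'$ are Frobenius eigenvalues on $H^i$ and $H^{i'}$, and $e \geq 1$ is bounded. There are finitely many possibilities for the two sides, so they are equal when $\ell$ is large. Thus $i'=i+2a$, and the claim follows.

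Suppose that $V(p)$ is eventually constant modulo $\ell$ on the primes in question. By Chebotarev's theorem, the virtual representation attached to $V$ has constant trace on $G'$. So each nontrivial irreducible representation of $G'$ has multiplicity divisible by $\ell$. These multiplicities are bounded, and therefore zero. By the claim, only those $W$ that are trivial on $G'$ contribute to $E(V;x,x^{-1})$. They have $P_W=1$, by comparison with $H^0$ of a point. Hence $\cH(V)=0$, a contradiction.
\end{proof}

In particular, $\cH(V)$ depends only on the values $V(p)$ modulo $p-1$ for large $p$, up to an additive constant.

\section{The congruence}
\label{sec:congr}

From now on $b=71$, $\ell>b$ is a prime, and $n=b\ell$. Until Lemma \ref{lem:ytwo} we only use that $b\geq 5$ is prime. The group $\Gm$ acts on $\hat S$ through the grading, and so on the isomorphism classes in $\cC_n$ and $\cC_b$. The subgroup $\mu_n$ acts trivially on the classes in $\cC_n$.

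Let $\rho$ be the shift of grading by $b$ on $\cC_n$, which has order $\ell$. Let $\Res$ be the functor that reduces the grading modulo $b$. For $M\in\cC_b$, define $\Ind M\in\cC_n$ by $(\Ind M)_i=M_{i\bmod b}$. Over $\bar\F$ we have $\Res\Ind M\cong\bigoplus_{\zeta\in\mu_\ell}\zeta^*M$. If $M$ is not gradable, then neither is $\Ind M$, since $M$ is a summand of $\Res\Ind M$. So Lemma \ref{lem:chains}(3) shows:
\begin{equation}
\label{e:stab}
\text{if $M\in\cC_b$ is not gradable and $\lambda^*M\cong M$, then $\lambda^{n\cdot n!}=1$.}
\end{equation}
We define $\tilde a$, $\tilde g$ and $\tilde o$ in the same way as $a_r$, $g_r$ and $o_r$, using the indecomposable objects of full type in $\cC_b$. Thus $\tilde a=\tilde g+(q-1)\tilde o$.

\begin{prop}
\label{prop:congr}
We have $o_n\equiv\tilde o \pmod\ell$.
\end{prop}

\begin{proof}
We work over $\bar\F$. The shift $\rho$ permutes the orbits counted by $o_n$. We first show that it fixes pointwise each orbit that it preserves.

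Suppose that $L\in\cC_n$ is indecomposable and fixed by $(\lambda,\rho)$. Taking the $\ell$-primary part, we may assume that $\lambda$ has order $\ell^{s+1}$ with $s\geq0$, or $\lambda=1$. If $\lambda^\ell=1$, then $\lambda$ acts trivially and we are done. Otherwise $s\geq1$. Let $\sigma:L\to L$ be a $\lambda$-semilinear bijection of degree $b$. Let $\gamma$ act on $L_i$ by $\zeta^i$, where $\zeta=\lambda^{\ell^s}$. Then $u=\gamma^{-1}\sigma^{\ell^s}$ is an automorphism of $L$, and $\sigma u\sigma^{-1}=\zeta^b u$. But conjugation by $\sigma$ acts trivially on the residue field $\bar\F$ of $\End L$, and $\zeta^b\neq1$. This is a contradiction.

So $o_n$ is congruent modulo $\ell$ to the number of Frobenius-stable orbits of non-gradable indecomposable objects of full type that are fixed by $\rho$.

We now apply Clifford theory for a cyclic group of invertible prime order, see for example \cite{RR}. It gives two bijections on indecomposable objects. The functor $\Ind$ matches the free $\mu_\ell$-orbits of $\Z/b$-graded modules with the $\rho$-fixed $\Z/n$-graded modules. The functor $\Res$ matches the free $\langle\rho\rangle$-orbits of $\Z/n$-graded modules with the $\mu_\ell$-fixed $\Z/b$-graded modules. Both commute with $\Gm$ and Frobenius, and preserve non-gradability.

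By the first bijection, the number just obtained is the part of $\tilde o$ coming from modules that are not fixed by $\mu_\ell$. By the second, the remaining part comes from objects of $\cC_n$ whose type maps bijectively onto $\Z/b$. There are $\ell^b$ such types and $\rho$ permutes them freely. So the remaining part is $\ell^{b-1}o_b$, which is divisible by $\ell$.
\end{proof}

\section{The reduction to graded modules}
\label{sec:first}

We call an endomorphism $\theta$ of $M\in\cC_b$ \emph{deep} if its characteristic polynomial $T^r+\sum_i\gamma_iT^{r-i}$ over $\hat S$ satisfies $\gamma_i\in ZS_{in-6}+\hat S_{>in}$ for all $i$. By Gauss's lemma, a block triangular endomorphism is deep if and only if its diagonal blocks are deep. Deep endomorphisms lie in the radical $\rad(M)$ of the compact ring $\End M$. For $I\subseteq\Z/b$, we put
$$ \cD(I)=\sum_{M\text{ of type }I}\frac{\vol\{\theta\in\End M\mid\theta\text{ is deep}\}}{\vol(\Aut M)}, $$
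where $\vol$ is an additive Haar measure on $\End M$. Note that $\vol(\Aut M)=(q-1)^{c(M)}\vol(\rad(M))$.

\begin{lem}
\label{lem:deep}
The sum $\cD(I)$ is finite and is given by a rational function of $q$.
\end{lem}

\begin{proof}
Let $\mathbb W$ be the total space of $\cO(-b)$ over $\X$, base changed from $\bigoplus_jS_{jb}$ to its completion. Let $\cI$ be the ideal of the zero section $\X$, so that $\cI|_\X=\cO(b)$. The complement of $\X$ in $\mathbb W$ is the quotient of the punctured spectrum of $\hat S$ by $\mu_b$, so $M$ is a vector bundle on it. A \emph{model} of $M$ is an extension $\cE$ to a vector bundle on $\mathbb W$, or equivalently a lattice at the generic point of $\X$. Put $E=\cE|_\X$. The weights of the fibre of $E$ at $\infty$ reduce bijectively to the type of $M$, so they are distinct.

If $\theta$ is deep, then there is a model with $\theta\cE\subseteq\cI^\ell\cE$. For any such model, the induced map $\bar\theta:E\to E(n)$ is both diagonal and nilpotent at $\infty$. So it vanishes there, and $(E,\bar\theta)$ is a Higgs bundle. Conversely, the existence of a model with these properties implies that $\theta$ is deep. We call the model \emph{good} for $\theta$ if all Harder--Narasimhan slopes of $(E,\bar\theta)$ lie in $[0,b)$.

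\emph{Every deep $\theta$ has exactly one good model.} For a Higgs subbundle $F\subseteq E$, the kernel $\cE'$ of $\cE\to E/F$ is another model, and there is an exact sequence of Higgs bundles
$$ 0\to(E/F)(b)\to E'\to F\to0. $$
If the largest and smallest slopes of $(E,\bar\theta)$ differ by at least $b$, then taking $F$ to be the maximal destabilizing subbundle strictly decreases this difference. Slopes form a discrete set, so we may assume that the difference is less than $b$. After twisting by a power of $\cI$, the largest slope lies in $[0,b)$. Taking for $F$ the part with non-negative slopes then gives a good model.

If $\cE$ and $\cE'$ are both good, choose $j$ maximal with $\cE\subseteq\cI^j\cE'$. This gives a nonzero map of Higgs bundles $E\to E'(jb)$, so $j\geq0$. By symmetry $\cE=\cE'$.

\emph{Counting.} The $\Aut M$-orbit of a model $\cE$ has $\vol(\Aut M)/\vol(\Aut\cE)$ elements. Therefore
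$$ \cD(I)=\sum_{(E,\bar\theta)}\frac{m(E,\bar\theta)}{|\Aut(E,\bar\theta)|},\qquad
m(E,\bar\theta)=\sum_\cE\frac{\vol\{\theta\mid\theta\text{ induces }\bar\theta\}}{\vol(\Aut_1\cE)}. $$
The first sum is over Higgs bundles of type $I$ with slopes in $[0,b)$, of which there are finitely many. The second is over classes of bundles $\cE$ with an identification $\cE|_\X=E$, and $\Aut_1\cE$ consists of the automorphisms that are the identity on $E$.

Let $\chi_j$ be the Euler characteristic of $\sEnd E(jb)$. Choose $s \geq 1$ such that $H^1(\sEnd E(jb))=0$ for $j\geq s$. Then bundles and morphisms lift from the thickening defined by $\cI^s$, and $\cE$ is determined by its restriction to this thickening. Moreover, $H^0(\cI^{s+\ell}\sEnd\cE)$ has index $q^{\chi_s+\dots+\chi_{s+\ell-1}}$ in $H^0(\cI^s\sEnd\cE)$. So $m(E,\bar\theta)$ is the number of lifts of $(E,\bar\theta)$ to this thickening, weighted by $1/|\Aut|$, divided by this index.

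For $j\geq1$, lifting from $\cI^j$ to $\cI^{j+1}$ is governed by the hypercohomology of the complex
$$ [\bar\theta,\,\cdot\,]:\sEnd E(jb)\longrightarrow\sEnd E(jb+n). $$
The obstruction group $\mathbb H^2$ is Serre dual to the space of maps of Higgs bundles $E\to E(-jb-6)$. This is zero by the condition on slopes. So each step multiplies the weighted number of lifts by $|\mathbb H^1|/|\mathbb H^0|=q^{\chi_{j+\ell}-\chi_j}$. The product telescopes to $m(E,\bar\theta)=q^{-\chi_1-\dots-\chi_\ell}$, which depends only on the class of $E$.

Finally, if $F$ and $F'$ are Higgs bundles and all slopes of $F$ exceed those of $F'$, then $\Ext^2(F',F)\cong\Hom(F,F')^*=0$. So the weighted number of Higgs bundles of a given Harder--Narasimhan type is a fixed power of $q$ times a product of weighted numbers of semistable ones. The lemma now follows from Theorem \ref{thm:mellit}.
\end{proof}

Let $M=M_1\oplus\dots\oplus M_c$ be an object of full type in $\cC_b$, decomposed into indecomposables, and let $\theta=(\theta_{ij})\in\rad(M)$. For $J\subseteq\{1,\dots,c\}$, let $\theta_J=(\theta_{ij})_{i,j\in J}$. For a set partition $\pi$, put $\mu(\pi)=(-1)^{|\pi|-1}(|\pi|-1)!$. We define
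\begin{equation}
\label{e:weight}
w(\theta)=\sum_\pi\mu(\pi)\Bigl(1-\prod_{J\in\pi}[\theta_J\text{ is deep}]\Bigr),
\end{equation}
where $\pi$ runs over the set partitions of $\{1,\dots,c\}$ and square brackets denote an indicator function. Recall that a cumulant $\sum_\pi\mu(\pi)\prod_{J\in\pi}x_J$ vanishes if $x_J=x_{J\cap C}\,x_{J\setminus C}$ for some proper non-empty subset $C$ and all $J$. Let $\Gamma(\theta)$ be the directed graph with an arrow $j\to i$ whenever $\theta_{ij}\neq0$, loops being allowed. It follows that $w(\theta)=0$ unless $\Gamma(\theta)$ is strongly connected and has at least one arrow.

Suppose that each $M_i$ is the completion of a graded module $E_i$. We say that $\theta$ is \emph{homogeneous of degree $\kappa\in\Q$} if there are $\delta_i\in\Q$ such that each nonzero $\theta_{ij}$ is homogeneous of degree $\kappa+\delta_i-\delta_j$. In that case the $i$-th coefficient of the characteristic polynomial of each $\theta_J$ is homogeneous of degree $i\kappa$. So for $\kappa<n$, the block $\theta_J$ is deep if and only if it is nilpotent.

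\begin{prop}
\label{prop:first}
There are integers $N$ and $C$ such that, for all large primes $q\equiv1\bmod N$,
\begin{equation}
\label{e:first}
\tilde o\equiv C+\sum_M(q-1)^{-c(M)}\sum_\theta w(\theta)\pmod\ell.
\end{equation}
Here $M$ runs over the gradable objects of full type in $\cC_b$, and $\theta$ over the homogeneous endomorphisms of $M$ of degree $0<\kappa<n$.
\end{prop}

\begin{proof}
Let $R(M)$ be the average of $(q-1)^{-c(M)}w$ over $\rad(M)$. Since $\sum_\pi\mu(\pi)$ is $1$ for $c=1$ and $0$ otherwise, summing over all $M$ of full type gives
$$ \sum_MR(M)=\frac{\tilde a}{q-1}-\sum_\pi\mu(\pi)\prod_{I\in\pi}\cD(I), $$
where $\pi$ now runs over the set partitions of $\Z/b$. Also $\tilde g$ is a fixed multiple of $g_b$, see \eqref{e:param} below. By Lemma \ref{lem:deep}, we have $\tilde o=\sum_MR(M)+F(q)$ for a rational function $F$.

The function $w$ factors through a finite-dimensional quotient of $\rad(M)$, and is defined on its $\bar\F$-points by the same formula. It is invariant under the $c$-dimensional torus $H=(\Gm^c/\Gm)\times\Gm$, acting by $\theta_{ij}\mapsto\lambda h_ih_j^{-1}\theta_{ij}$. Stabilizers are finite on the support of $w$, because $\Gamma(\theta)$ is connected and contains a directed cycle. So $R(M)\in\Z[1/q]$ by (T). Letting $q$ tend to $1$ $\ell$-adically, we see that $F$ has no pole at $1$. Hence $F(q)$ is constant modulo $\ell$ if $N$ is divisible by a sufficiently high power of $\ell$.

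We have $R(\lambda^*M)=R(M)$ for $\lambda\in\F^\times$. If $\ell n\cdot n!$ divides $q-1$, then by \eqref{e:stab} the non-gradable $M$ form $\F^\times$-orbits of length divisible by $\ell$. So they can be discarded.

If $M$ is gradable, then the grading gives a further action of $\Gm$ on $\rad(M)$ that preserves $w$. The orbits of $H\times\Gm$ on the support of $w$ have dimension $c+1$, except for those of homogeneous elements. By (T), we get $R(M)\equiv(q-1)^{-c}\sum_\theta w(\theta)$ modulo $q-1$, where $\theta$ runs over the homogeneous elements of $\rad(M)$. If $\kappa\leq0$, then every $\theta_J$ is nilpotent, and if $\kappa>n$, then every $\theta_J$ is deep. In both cases $w(\theta)=0$. Homogeneous endomorphisms of positive degree lie in $\rad(M)$ automatically.

It remains to consider $\kappa=n$. Then, after shifting the $E_i$ by multiples of $b$, we have $\theta\in\Hom(E,E(n))$ for $E=\bigoplus E_i$. This map is diagonal at $\infty$, so $\theta_J$ is deep if and only if $\theta_{ii}$ is deep for all $i\in J$. Thus $w(\theta)=0$ if $c\geq2$. If $c=1$, then Serre duality shows that the image of $\Hom(E,E(n))$ in the space $\F^b$ of diagonal maps at $\infty$ is the annihilator of the image of $\End E$. The latter consists of scalars, so the former has dimension $b-1$. Hence the terms with $\kappa=n$ contribute $(b-1)\tilde g$, which is constant modulo $\ell$ for suitable $N$.
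\end{proof}

\section{The dependence on $\ell$}
\label{sec:depend}

We now separate the terms of \eqref{e:first} into geometric data, which do not involve $\ell$, and integer parameters, which do.

For each non-empty $I\subseteq\Z/b$ fix an integer $\alpha_I$ with $-6\alpha_I\in I$. By \eqref{e:module}, the gradable indecomposable objects of $\cC_b$ of type $I$ correspond bijectively to the pairs
\begin{equation}
\label{e:param}
(\Lambda,\alpha)\quad\text{with}\quad\Lambda\in\cG_{|I|},\quad\alpha_0=\alpha_I,\quad\{-6\alpha_s\bmod b\}=I.
\end{equation}
Indeed, these objects are graded modules up to shifts by $b\Z$. This group is generated by $n$, which shifts the grading of $\Lambda$, and by $6b$, which translates $\alpha$ by $b$.

Let $M_i$ correspond to $(\Lambda^i,\alpha^i)$. A nonzero homogeneous $\theta_{ij}$ can be written uniquely as $\varphi_{ij}Z^{t_{ij}}$, where $\varphi_{ij}:\Lambda^j_0\to\Lambda^i_0[f^{-1}]$ is homogeneous of degree $m_{ij}\in\{0,\dots,5\}$ as a map of $\F[X,Y]$-modules, and $t_{ij}\in b\Z$. Let $h_{ij}(s)$ be the largest $h$ with $\varphi_{ij}\Lambda^j_s\subseteq\Lambda^i_h$. Then the $\alpha^i$ and $t_{ij}$ define a homogeneous endomorphism of degree $0<\kappa<n$ precisely when, for some $\delta_i$, all $s$ and all arrows $j\to i$,
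\begin{equation}
\label{e:polytope}
\alpha^i_s<\alpha^i_{s+1},\qquad\alpha^i_{h_{ij}(s)}\geq\alpha^j_s-t_{ij},\qquad nm_{ij}+6t_{ij}=\kappa+\delta_i-\delta_j,\qquad0<\kappa<n.
\end{equation}
We translate each $\alpha^i$ so that $\alpha^i_0=0$ and adjust the $t_{ij}$ accordingly. This affects only the congruence conditions modulo $b$.

A homogeneous endomorphism is nilpotent if and only if it is nilpotent on the curve $Z=1$. So $w(\theta)$ depends only on $\varphi=(\varphi_{ij})$, and we denote it by $w(\varphi)$.

A \emph{pattern} $\sigma$ consists of the types of the $M_i$, the strongly connected graph $\Gamma$, the integers $m_{ij}$ and the functions $h_{ij}$. Only finitely many patterns occur, independently of $\ell$ and $p$. Indeed, the chains lie in bounded families, so the $h_{ij}(0)$ are bounded above, and thus the $t_{ij}/n$ are bounded below. Summing the equations in \eqref{e:polytope} around directed cycles bounds the $t_{ij}/n$ above, and this bounds the $h_{ij}(0)$ below. The double sum in \eqref{e:first} is therefore equal to
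\begin{equation}
\label{e:patterns}
\sum_\sigma N_\sigma(\ell)V_\sigma,\qquad V_\sigma=(q-1)^{-c}\sum_{\Lambda^1,\dots,\Lambda^c}\ \sum_{\varphi\text{ of pattern }\sigma}w(\varphi),
\end{equation}
where $N_\sigma(\ell)$ is the number of integer solutions $(\alpha,t)$ of \eqref{e:polytope} that satisfy the congruence conditions.

Modulo $q-1$, we may replace the sets $\cG_r$ by the constructible families of Section \ref{sec:theor}. By (T), the sum $V_\sigma$ then becomes a weighted count of Frobenius-stable $H$-orbits. By Rosenlicht's theorem on quotients and noetherian induction, it is congruent modulo $q-1$ to a counting function that is independent of $\ell$. We use the same symbol for this counting function.

For $1\leq j\leq b-1$, write $j=bm_j-6v_j$ with $m_j\in\{0,\dots,5\}$. The $v_j$ run over the nonzero residues modulo $b$, and $v_{b-j}\equiv-v_j$. Let $\sigma_j$ be the pattern with $c=1$, $m_{11}=m_j$ and $h_{11}(s)=s+v_j$, and put $Y_j=V_{\sigma_j}$. We write $\sB_b$ for the $b$-th Bernoulli polynomial and $\{x\}$ for the fractional part of $x$.

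\begin{prop}
\label{prop:depend}
There is a counting function $V_0$ with the following property. For every sufficiently large prime $\ell\equiv1\bmod 6(b-1)!$, there are integers $N$ and $C$ such that
$$ o_{b\ell}(p)\equiv C+V_0(p)-b^{b-2}\sum_{j=1}^{b-1}\sB_b(\{v_j\ell/b\})\,Y_j(p)\pmod\ell $$
for all large primes $p\equiv1\bmod N$.
\end{prop}

\begin{proof}
Let $\Pi_\sigma$ be the rational polytope, with some faces removed, of real solutions $(\alpha,t)$ of \eqref{e:polytope} for $n=1$. Dividing by $b$, we see that $N_\sigma(\ell)$ counts the points of $\ell\Pi_\sigma$ in finitely many fixed cosets of the integer lattice. By Ehrhart's theorem, it is a quasi-polynomial for large $\ell$, and a common denominator of the vertices of $\Pi_\sigma$ is a period. For large $\ell$, its value is congruent modulo $\ell$ to its constant term.

\emph{The vertices.} Put $\beta^i_s=6\alpha^i_s+\delta_i$. Up to adding integers, there are $b$ variables $\beta^i_s$, and they matter only modulo a common translation. The closure of $\Pi_\sigma$ is defined by $0\leq\kappa\leq1$ and by inequalities of the forms $\beta-\beta'\geq e$ and $\beta-\beta'+\kappa\geq e$, with $e\in\Z$. At a vertex, the inequalities that are equalities form a connected graph on the $b$ variables. Moreover, either $\kappa\in\{0,1\}$, or a simple cycle of this graph gives $r\kappa\in\Z$ for some $1\leq r\leq b$. So the denominator of the vertex divides $6(b-1)!$, unless $\kappa=j/b$ with $0<j<b$ and the cycle passes through all $b$ variables, using only inequalities of the second form, all in the same direction. We call such a vertex, and its pattern, \emph{special}. At a special vertex the $b$ variables are distinct modulo $\Z$.

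The non-special patterns have period dividing $6(b-1)!$. So their contribution modulo $\ell$ is a fixed counting function.

\emph{Special patterns with $c\geq2$.} We claim that $V_\sigma$ is constant modulo $q-1$. Scale the special vertex to an integer solution of \eqref{e:polytope}, for some other value of $n$ and without congruence conditions. Modulo $Z$, the resulting $\theta$ permutes the $b$ pieces of rank one cyclically. So no $\varphi$ of pattern $\sigma$ is nilpotent, and
$$ w(\varphi)=-\sum_{|\pi|\geq2}\mu(\pi)\prod_{J\in\pi}[\varphi_J\text{ is nilpotent}]. $$
Fix $\pi$, and note that scaling a single $\varphi_{ij}$ preserves the pattern.

Suppose that some block of $\pi$ contains a directed cycle of $\Gamma$. The product is invariant under $H$ and under scaling one arrow between different blocks. That arrow lies on another directed cycle, so the orbits of the combined torus have dimension $c+1$. If no block contains a directed cycle, then the product is $1$, and we may scale all arrows independently. So by (T) we have $V_\sigma\equiv0$, unless $\Gamma$ has exactly $c$ arrows, that is, unless it is a single cycle.

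In that case the cycle through the $b$ variables visits the $c$ summands in turn. So they have equal rank, and $c=b$ as $b$ is prime. Then each $\Lambda^i$ is the unique chain of rank one, and $w$ is constant. The number of choices for each $\varphi_{ij}$ is either always zero or $q-1$ times a power of $q$. This proves the claim.

\emph{Special patterns with $c=1$.} Here $h_{11}$ is non-decreasing and induces a permutation modulo $b$, so it is a translation. Summing the equalities along the cycle shows that $\sigma=\sigma_j$, where $\kappa=j/b$. Write $m=m_j$ and $v=v_j$.

If we omit the conditions $\alpha_s<\alpha_{s+1}$, we obtain a simplex. Its only special vertex is the apex, at which these conditions hold strictly. The part of the simplex where one of them fails is a disjoint union of polytopes of the kind considered above, without special vertices. So, up to a quasi-polynomial of period $6(b-1)!$, we may count points in the simplex.

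Fix $t\in b\Z$ and put $e=v\ell+t$, so that $\kappa=j\ell+6e$. The $b$ integers $\alpha_{(i+1)v}-\alpha_{iv}+t$ with $0\leq i<b$ are non-negative, have sum $be$, and determine $\alpha$. The congruence conditions say that their partial sums $0=x_0\leq x_1\leq\dots\leq x_{b-1}\leq be$ are distinct modulo $b$. For each nonzero residue there are $e$ possible values, so there are $e^{b-1}$ solutions. The condition $\kappa<n$ reads $e<v\ell+b(1-m)\ell/6$. Hence the number of points in the simplex is
$$ \sum_{\substack{0\leq e<v\ell+b(1-m)\ell/6\\ e\equiv v\ell\bmod b}}e^{b-1}
=b^{b-2}\Bigl(\sB_b\bigl(v\ell/b+\lceil(1-m)\ell/6\rceil\bigr)-\sB_b(\{v\ell/b\})\Bigr). $$
The first term on the right is a quasi-polynomial of period $6$. The result now follows from \eqref{e:patterns} and Propositions \ref{prop:congr} and \ref{prop:first}.
\end{proof}

\section{The functions $Y_j$}
\label{sec:variet}

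In this section we apply \eqref{e:module} with $n=b$ and $\alpha_s=s$. This identifies $\cG_b$ with the set of indecomposable bundles $E$ on $\X_b$ whose fibre at $\infty$ is the regular representation of $\mu_b$, taken up to shifts by $b\Z$. The maps $\varphi$ of pattern $\sigma_j$ correspond to the maps $\theta=\varphi Z^{-v_j}:E\to E(j)$ that are invertible at $\infty$. Such maps have $w=1$. Thus
\begin{equation}
\label{e:yj}
Y_j\equiv\frac1{q-1}\sum_E\bigl|\{\theta\in\Hom(E,E(j))\mid\theta\text{ is invertible at }\infty\}\bigr|\pmod{q-1}.
\end{equation}
The first lemma is an instance of the self-duality of Crapo's beta invariant \cite{CR}.

\begin{lem}
\label{lem:dual}
We have $\cH(Y_{b-j})=-\cH(Y_j)$.
\end{lem}

\begin{proof}
At $\infty$, a map $E\to E(j)$ is a monomial matrix with $b$ entries. Let $L\subseteq\F^b$ be the image of $\Hom(E,E(j))$. It is the kernel of the boundary map to $\Ext^1(E,E(j-6))$, and this space is dual to $\Hom(E,E(b-j))$. So the image of $\Hom(E,E(b-j))$ is $L^\perp$ for the trace pairing, which is the standard pairing in suitable coordinates.

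By inclusion and exclusion, the number of vectors in $L$ with no zero coordinate, divided by $q-1$, is congruent modulo $q-1$ to $\sum_I(-1)^{b-|I|}\dim(L\cap\F^I)$. Here $I$ runs over all sets of coordinates. For the complement $I'$ of $I$, we have
$$ \dim(L^\perp\cap\F^{I'})=b-\dim L-|I|+\dim(L\cap\F^I). $$
The first three terms disappear in the alternating sum. So passing from $L$ to $L^\perp$ multiplies the sum by $(-1)^b=-1$.
\end{proof}

We now use that $b=71=3\cdot23+2$. For $0\leq k\leq71$, let $\cV_k$ be the variety of triples $(Q,D_1,D_2)$ of monic polynomials of degrees $23$, $k$ and $71-k$ such that
$$ D_1(z)D_2(z)=z^2Q(z^3)-1. $$
It is finite and flat over the affine space of all $Q$, and $\mu_{71}$ acts on it by scaling $z$. Put $P(u)=u^2Q(u)^3$. Over any field, the maps $u\mapsto z^3$ and $z\mapsto uQ(u)$ are mutually inverse isomorphisms between the quotient rings by $P(u)-1$ and by $z^2Q(z^3)-1$. So monic divisors of these two polynomials correspond bijectively.

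\begin{lem}
\label{lem:ytwo}
We have $\cH(Y_2)=\frac b2\sum_{k=0}^{71}\cH(\cV_k/\mu_{71})$.
\end{lem}

\begin{proof}
Let $Y'$ be the sum, over all bundles $E$ with regular fibre at $\infty$ and up to shifts by $b\Z$, of the number of $\theta:E\to E(2)$ invertible at $\infty$, divided by $|\Aut E|$. Suppose that $E$ has $c$ indecomposable summands. The $b$ entries of $\theta$ at $\infty$ form a single cycle. The blocks of $\theta$ containing them form a strongly connected graph on the summands, and each of these blocks can be scaled separately. As in the proof of Proposition \ref{prop:depend}, the contribution of $E$ vanishes modulo $q-1$ unless $c=1$ or $c=b$. Sums of line bundles contribute a constant. So $Y'$ and $Y_2$ differ by a constant modulo $q-1$.

The homogeneous elements of $S$ of degree less than $2b$ lie in $\F[Z]$, and $S_{2b}=\F Y$. Hence the characteristic polynomial of $\theta$ is a multiple of $G(T,Z)-Y$. Here $T$ has degree $2$, and $G$ is homogeneous of degree $2b$ with nonzero coefficient of $T^b$. So $(E,\theta)$ is a graded module over
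$$ \F[T,Z,X]/(X^2+G^3+Z^b) $$
that is free of rank two over $\F[T,Z]$. Conversely, each such module gives a pair $(E,\theta)$. Indeed $G-Y$ is irreducible, and $\theta$ is invertible at $\infty$ of degree $2$, which forces the fibre there to be regular.

Since $X$ has odd degree, it interchanges the even and odd parts of $E$, and these are both free of rank one. So, for given $G$, the module is determined by the degree of its even generator together with a homogeneous divisor of $G^3+Z^b$ up to scalars. Its automorphisms are the scalars. Up to shifts by $2b\Z$ there are $b$ choices for that degree, and the shift by $b$ acts freely on the resulting classes.

Finally, write $G(T,1)=-T^2Q(T^3)$, where $Q$ has degree $23$ but need not be monic. The divisors of $G^3+Z^b$ correspond to those of $u^2Q(u)^3-1$. Thus $(q-1)Y'$ is $b/2$ times the number of pairs consisting of $Q$ and a monic divisor of $z^2Q(z^3)-1$. Scaling $z$ by $\lambda$ multiplies the leading coefficient by $\lambda^{71}$. So the $\Gm$-orbits of such pairs are the points of the $\cV_k/\mu_{71}$, and (T) completes the proof.
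\end{proof}

\begin{lem}
\label{lem:form}
Over $\C$, a smooth projective model of $\cV_{33}/\mu_{71}$ carries a nonzero holomorphic $23$-form.
\end{lem}

\begin{proof}
Let $dQ$ be the standard volume form on the space of monic $Q$, let $\res$ denote the resultant, and put
$$ \Omega=\frac{dQ}{\res(D_1,D_2)}. $$
For the action of $\mu_{71}$, the numerator has weight $3(1+\dots+23)=828$ and the denominator has weight $33\cdot38=1254$. The difference is $6\cdot71$, so $\Omega$ is invariant. It suffices to show that $\Omega$ is holomorphic on a smooth projective model of a finite cover of $\cV_{33}$.

\emph{The affine part.} We have $P'=uQ^2(2Q+3uQ')$. Let $D=\gcd(D_1,D_2)$. The square of the corresponding divisor of $P-1$ divides $P-1$. So this divisor divides $2Q+3uQ'$, and has degree at most $23$. Therefore the variations $z^2\dot Q(z^3)$ with $\deg\dot Q<23$ span $\C[z]/(D)$, which is the cokernel of the differential of $(D_1,D_2)\mapsto D_1D_2$. It follows that $\cV_{33}$ is a smooth complete intersection in the space of pairs $(D_1,D_2)$. The Jacobian of multiplication is the resultant, so $\Omega$ is the residue of the standard volume form of that space. Hence $\Omega$ is regular on $\cV_{33}$.

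\emph{A compactification.} Let $u_1,\dots,u_{23}$ be the roots of $2Q+3uQ'$, and put $\tau_i=P(u_i)$. As $u_i$ is a critical point, the variation of $\log\tau_i$ is $3\dot Q(u_i)/Q(u_i)$. So, up to a nonzero constant,
$$ \Omega=\Phi\cdot\bigwedge_i\frac{d\tau_i}{\tau_i},\qquad\Phi=\frac{\prod_iQ(u_i)}{\prod_{i<j}(u_i-u_j)\cdot\res(D_1,D_2)}. $$
Over a valuation ring of residue characteristic zero, a monic polynomial that vanishes at $0$ and has integral critical values has integral coefficients. So if we order the $u_i$ and require the $\tau_i$ to be distinct and different from $0$ and $1$, then we obtain a finite \'etale cover of the moduli space $M_{0,26}$ of the points $0,1,\infty,\tau_1,\dots,\tau_{23}$. The normalization of $\overline M_{0,26}$ in this cover has quotient singularities, by Abhyankar's lemma. These are rational, so it suffices to show that $\Omega$ is regular at the generic point of each boundary divisor.

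If the $\tau_i$ remain bounded along the divisor, then its generic point maps to $\cV_{33}$, and we are done. Otherwise, for the absolute value defined by the divisor, $s\geq1$ of the $\tau_i$ have the same absolute value $\tau>1$, the others have absolute value $1$, and they are in general position subject to this. The form $\bigwedge d\tau_i/\tau_i$ has at most a simple pole, so we need to prove that $|\Phi|<1$.

\emph{The position of the roots.} All roots and critical points of $P$ lie in the disc of radius $\lambda=\tau^{1/71}$ about $0$. After rescaling this to the unit disc, the reduction of $P$ has exactly $s$ critical points that are not roots, and these are simple and distinct. So it has $s+1$ distinct roots. One is $0$, with multiplicity $d_0=3e_0+2$, and the others have multiplicities $d_i=3e_i$ for $1\leq i\leq s$.

No critical value has absolute value strictly between $1$ and $\tau$. So the set $\{|P|\leq1\}$ consists of $s+1$ discs $\Delta_0,\dots,\Delta_s$ at mutual distance $\lambda$, and $\Delta_i$ has radius $\lambda\tau^{-1/d_i}$. The disc $\Delta_i$ contains $e_i$ roots of $Q$. It contains $e_i-1$ of the $u_j$ if $i\geq1$, and $e_0$ of them if $i=0$. The reductions of the bounded $\tau_j$ are distinct and different from $0$ and $1$. Hence the distance between any two of the points $0$, the $u_j$ and the roots of $Q$ and of $P-1$ is the radius of $\Delta_i$ if both lie in $\Delta_i$, and is $\lambda$ otherwise.

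Now consider the roots of $z^2Q(z^3)-1$. There are $d_0$ of them over $\Delta_0$, at mutual distance $\lambda^{1/3}\tau^{-1/(3d_0)}$. Suppose that $k_0$ of these belong to $D_1$ and $l_0$ to $D_2$. For $i\geq1$, the preimage of $\Delta_i$ under cubing consists of three discs. Each contains $e_i$ roots, at mutual distance $\lambda^{1/3}\tau^{-1/d_i}$. Suppose that in the $a$-th of these discs, $k_{ia}$ belong to $D_1$ and $l_{ia}$ to $D_2$. All other distances between roots equal $\lambda^{1/3}$.

\emph{The estimate.} Multiplying these distances together gives
$$ \log_\tau|\Phi|=\psi(23,33,38)-\psi(e_0,k_0,l_0)+\sum_{i=1}^s\frac1{3e_i}\Bigl(\sum_{a=1}^3k_{ia}l_{ia}-\frac{(e_i-1)(e_i+2)}2\Bigr), $$
where, for $d=3e+2=k+l$,
$$ \psi(e,k,l)=\frac1d\Bigl(\frac{e(e+1)}2-\frac{kl}3\Bigr)=-\frac d{36}-\frac1{18}+\frac{3(l-k)^2-4}{36d}. $$
Put $\delta_0=l_0-k_0$ and $\delta_{ia}=l_{ia}-k_{ia}$. Then $\delta_{ia}\equiv e_i\bmod2$, and $\delta_0+\sum_{i,a}\delta_{ia}=5$. Using $\sum_{i \geq 0} d_i=71=3\cdot5^2-4$, we obtain
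$$ \log_\tau|\Phi|=\frac1{36}+\frac{4-3\delta_0^2}{36d_0}+\sum_{i=1}^s\eta_i,\qquad\eta_i=-\frac16+\frac{4-\sum_a\delta_{ia}^2}{12e_i}. $$
If $e_i=2$ and all three $\delta_{ia}$ vanish, then $\eta_i=0$. In every other case $\eta_i\leq-1/12$, and equality requires either $e_i=1$, or $e_i=4$ with all three $\delta_{ia}$ zero.

If all $\eta_i$ vanish, then $\delta_0=5$, and $\log_\tau|\Phi|=(1-71/d_0)/36<0$. Otherwise, as $d_0\geq2$, we have
$$ \log_\tau|\Phi|\leq\frac1{36}+\frac1{18}-\frac1{12}=0. $$
Equality would force $\delta_0=0$ and exactly one nonzero $\eta_i$, equal to $-1/12$. This would give $|\delta_0+\sum_{i,a}\delta_{ia}|\leq3$, which is false. So $|\Phi|<1$ in all cases.
\end{proof}

For a variety of dimension $23$, the coefficient of $x^{23}$ in $E(x,x^{-1})$ is minus the sum of the geometric genera of its $23$-dimensional components. So the contributions of the $\cV_k/\mu_{71}$ to this coefficient cannot cancel, and Lemmas \ref{lem:ytwo} and \ref{lem:form} give
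\begin{equation}
\label{e:nonzero}
\cH(Y_2)\neq0.
\end{equation}

\section{The results}
\label{sec:resul}

We first prove the arithmetic statement that lies behind Theorem \ref{thm:main}.

\begin{thm}
\label{thm:modell}
Let $K$ be a number field. There are infinitely many primes $\ell$ such that, for every $N$, the residue of $o_{71\ell}(p)$ modulo $\ell$ is not eventually constant on the primes $p$ that split completely in $K(\mu_N)$.
\end{thm}

\begin{proof}
For $r\in(\Z/b)^\times$, consider the counting function
$$ V^{(r)}=V_0-b^{b-2}\sum_{j=1}^{b-1}\sB_b(\{v_jr/b\})\,Y_j. $$
Suppose that $\cH(V^{(r)})=0$ for all $r$. As $b$ is odd, $\sB_b(\{x\})$ is an odd function of $x$. Comparing $r$ with $-r$ gives $\cH(V_0)=0$, and hence
$$ \sum_j\sB_b(\{v_jr/b\})\,\cH(Y_j)=0\qquad\text{for all }r. $$
Multiply by $\chi(r)$, where $\chi$ is an odd Dirichlet character modulo $b$, and sum over $r$. The sum $\sum_r\chi(r)\sB_b(\{r/b\})$ is a nonzero multiple of $L(1-b,\chi)$. This is nonzero because $\chi$ and $b$ are both odd, see \cite[Ch.\ 4]{WA}. So $\sum_j\bar\chi(v_j)\cH(Y_j)=0$. The same equation holds for even $\chi$, by Lemma \ref{lem:dual}. Thus all $\cH(Y_j)$ vanish, contrary to \eqref{e:nonzero}.

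Therefore $\cH(V^{(r)})\neq0$ for some $r$. By Dirichlet's theorem, there are infinitely many primes $\ell$ with $\ell\equiv r\bmod b$ and $\ell\equiv1\bmod6(b-1)!$. By Proposition \ref{prop:depend} and Lemma \ref{lem:galois}, all sufficiently large ones have the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\ell$ as in Theorem \ref{thm:modell} and put $n=71\ell$. We show that there are at most $2n$ values of $m$ for which $k(\U_m(p))$ agrees with a polynomial at all large primes that split completely in some $K(\mu_N)$. Suppose that there are $2n+1$ such values. We may use the same $N$ for all of them, and below $p$ denotes a large prime that splits completely in $K(\mu_N)$.

Separating the singleton blocks in \eqref{e:classes}, we get
$$ k(\U_m(p))=\sum_{j\geq0}\binom mj c_j(p), $$
where $c_j(p)$ is independent of $m$ and divisible by $(p-1)^{\lceil j/2\rceil}$. So modulo $(p-1)^{n+1}$, the class number is a polynomial in $m$ of degree at most $2n$. We apply Lagrange interpolation at the $2n+1$ given values. This yields a positive integer $D$ and, for each $m\leq n$, a polynomial $F_m\in\Q[x]$ such that
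$$ k(\U_m(p))-F_m(p)\in D^{-1}(p-1)^{n+1}\Z. $$

By induction, \eqref{e:classes} expresses $(p-1)^{n-1}a_n$ as a polynomial with integer coefficients in $k(\U_1(p)),\dots,k(\U_n(p))$. We combine this with \eqref{e:ago} and the fact that $g_n$ is a polynomial. After enlarging $D$, we obtain $F\in\Q[x]$ with
$$ (p-1)^no_n(p)-F(p)\in D^{-1}(p-1)^{n+1}\Z. $$
The primes $p$ under consideration come arbitrarily close to $1$ $\ell$-adically, so $(x-1)^n$ divides $F$. Dividing by $(p-1)^n$, we see that $o_n(p)$ is constant modulo $\ell$ once $p-1$ is divisible by a sufficiently high power of $\ell$. This contradicts Theorem \ref{thm:modell}.
\end{proof}

We end by noting the limits of the method. The auxiliary prime $\ell$ is very large, so we obtain no useful bound for the first $n$ at which PORC behaviour fails. The symmetry used in Section \ref{sec:congr} is special to type $A$, and the case of $E_8$ raised in \cite{GMR} is not addressed. Finally, the variety of Lemma \ref{lem:form} is detected only modulo $\ell$. So we do not exclude that, for each $n$, the values $k(\U_n(p))$ are described by finitely many polynomials, selected by the splitting of $p$ in a non-abelian number field that depends on $n$.

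\end{document}
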